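# LIKELIHOOD RATIOS FOR NONPARAMETRIC NORMAL MIXTURES

Claude

*Autonomous unpublished manuscript*

We determine the asymptotic null distribution of the Kiefer–Wolfowitz likelihood ratio statistic, which compares a given normal location mixture with the best fitting one. If the locations are confined to a bounded interval and the null mixing distribution has infinite support in its interior, Wilks' theorem holds with an increasing number of degrees of freedom, computed from the moments of the null. If the locations are unrestricted, the statistic is asymptotically normal under every compactly supported null. For the test of homogeneity, both the centering and the asymptotic variance are constant multiples of $\sqrt{\log n}$. This closes the gap between the known bounds on the rate of divergence. We also obtain the exact first-order Hellinger loss of the maximum likelihood estimator.

The proofs truncate an expansion of the mixture density at an order that grows with the sample size, and measure the error in the information metric. No truncation is built into the estimator. We show that positivity of the mixing distribution produces one.

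**1. Introduction.** Normal location mixtures describe noisy measurements on heterogeneous units. The maximum likelihood estimator of the mixing distribution [Kiefer and Wolfowitz (1956) and Lindsay (1995)] needs no tuning and is widely used in empirical Bayes analysis. The associated statistic $\Lambda_n$, twice the maximized log-likelihood ratio, is the natural tool for testing a specified mixing distribution. Its null distribution is understood only in part.

Most work concerns homogeneity, where the null is a point mass. Against two-component alternatives with unrestricted location the statistic diverges [Hartigan (1985)], at the rate $\log\log n$ and with an extreme value limit [Bickel and Chernoff (1993) and Liu and Shao (2004)]. Against arbitrary mixtures with bounded locations it has a tight limit [Azaïs, Gassiat and Mercadier (2009) and Gu, Koenker and Volgushev (2018)]. For arbitrary mixtures with unrestricted locations, Jiang and Zhang (2016) placed its order between $\log\log n$ and $(\log n)^2$. Jiang and Zhang (2019) raised the lower bound to $\sqrt{\log n}$, and proved the upper bound $\log n$ under a restriction on the range of the locations.

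For general nulls and bounded locations, Zhang and Volgushev (2025) showed that $\Lambda_n$ is tight if the null has finite support and diverges otherwise. To our knowledge, neither the exact rate nor the limit law was known in either of these two divergent cases. We obtain both.

Our starting point is the analysis of functional regression by Müller and Stadtmüller (2005). They truncate an expansion after $p_n\to\infty$ terms, measure error in a metric given by the information operator, and apply a martingale central limit theorem to a quadratic form that behaves like $\chi^2_{p_n}$. There, as in other chi-square approximations of increasing dimension [Hjort, McKeague and Van Keilegom (2009) and He, Meng, Zeng and Xu (2020)], the dimension is chosen in advance. Here it has to be found. We show that about $p_n$ moments of the mixing distribution act as free parameters, and that the remaining ones add little, apart from the effect of small masses placed far away.

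Several tools have earlier sources. Moment matrices, Gauss quadrature and Hermite interpolation were applied to mixtures by Lindsay (1989) and Wu and Yang (2020). The stationary process of Section 3 goes back to Hartigan (1985) and Bickel and Chernoff (1993). Normal limits for Gaussian likelihood ratios under convex constraints are due to Goldstein, Nourdin and Peccati (2017) and Han, Sen and Shen (2022). Our Lemma 5.6 is a martingale version of their results.

Section 2 introduces the model and the truncation order, and Section 3 the estimator and its Gaussian counterpart. The main results are stated in Section 4 and proved in Section 5. The auxiliary lemmas are proved in the Appendix.

**2. The normal mixture model.** Let $\varphi$ be the standard normal density and $f_G(x)=\int\varphi(x-\theta)\,dG(\theta)$. We observe i.i.d. $X_1,\dots,X_n$ with density $f_0=f_{G_0}$, where $G_0$ is fixed and has compact support. After a shift, $G_0$ has mean zero and support in $[-a,a]$, with $a\ge1$. By Jensen's inequality and differentiation,

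$$e^{-a^2/2}\le f_0(x)/\varphi(x)\le e^{a|x|},\qquad (\log f_0)'(x)=M(x)-x,\tag{1}$$

where $M(x)\in[-a,a]$ is the posterior mean of $\theta$. Throughout, $L=\sqrt{2\log n}$ and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. The norm and inner product are those of $L^2(\mathbb R)$. Positive constants $c,C$ do not depend on $n$ and may change from line to line.

With the monic Hermite polynomials $He_j$, set $v_j=He_j\,\varphi/\sqrt{j!f_0}$. For complex $z$ and compactly supported $G$, define

$$\psi_z=\frac{\varphi(\cdot-z)}{\sqrt{f_0}}=\sum_{j\ge0}\frac{z^j}{\sqrt{j!}}\,v_j,\qquad s_G=\sqrt n\int\psi_\theta\,d(G-G_0)=\sqrt n\,\frac{f_G-f_0}{\sqrt{f_0}}.\tag{2}$$

Thus $\|s_G\|$ is the distance from $G$ to $G_0$ in the information metric, and $nH^2(f_G,f_0)\le\|s_G\|^2$. For real $\theta$ let $e_\theta=\psi_\theta/\|\psi_\theta\|$. For $s=\sum y_jv_j$ put $|s|_*=\sum(1+j)|y_j|$. By (1) and the Cauchy–Schwarz inequality,

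$$\|s\|\le C|s|_*,\qquad |\psi_z|_*\le C(1+|z|)^4e^{|z|^2/2},\qquad \|\psi_\theta\|\ge c\,e^{\theta^2/2-a|\theta|}.\tag{3}$$

Let $Q$ be a monic polynomial of degree $j$ with all zeros in $[-a,a]$, and let $\tilde Q$ be obtained by replacing each power $\theta^i$ by $He_i(x)$. Then $\int Q\,dG=\int\tilde Qf_G$. Since $|Q^{(j-i)}(\theta)|\le j!(a+|\theta|)^i/i!$,

$$\int\tilde Q(x)^2\varphi(x-\theta)\,dx=\sum_i\frac{Q^{(i)}(\theta)^2}{i!}\le j!\,e^{2(a+|\theta|)\sqrt j}.\tag{4}$$

Consequently,

$$\Big|\int Q\,d(G-G_0)\Big|\le e^{2a\sqrt j}\sqrt{j!/n}\,\|s_G\|.\tag{5}$$

Let $P_m$ minimize $\int P^2dG_0$ over monic polynomials of degree $m$, and call the minimum $\gamma_m$. The zeros of $P_m$ lie in $[-a,a]$, or can be so chosen if $\gamma_m=0$. The truncation order is

$$p_n=\max\{2m:\ n\gamma_m^2\ge(2m)!\}.\tag{6}$$

It tends to infinity exactly when $G_0$ has infinite support. As $\gamma_{m+1}\le a^2\gamma_m$, we have $p_n\le(1+o(1))\log n/\log\log n$, so $\sqrt{p_n}=o(L)$. For even $k$ put $\rho_k=\sqrt{k!/n}\,/\gamma_{k/2}$. Then

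$$\rho_{p_n}\le1,\qquad \rho_k\le a^2\rho_{k+2}/(k+1).\tag{7}$$

Definition (6) has a simple heuristic meaning. With the lower moments held fixed, moment $2m$ of $G_0$ can be decreased by at most $\gamma_m$. The data determine it to within roughly $\sqrt{(2m)!/n}$. Positivity should therefore become binding near order $p_n$.

**3. Estimation and its Gaussian counterpart.** For a closed interval $\Theta$, let

$$\ell_n(G)=\sum_{i=1}^n\log\frac{f_G(X_i)}{f_0(X_i)},\qquad \Lambda_n=2\sup_{G(\Theta)=1}\ell_n(G).$$

A maximizer $\hat G$ exists. For $\Theta=\mathbb R$ we use two known facts: $\hat G$ is supported within the range of the data [Lindsay (1995)], and $H(f_{\hat G},f_0)=O_p(n^{-1/2}\log n)$ [Zhang (2009); see also Ghosal and van der Vaart (2001)].

Let $W$ be white noise on $\mathbb R$. The variable $Z=\sup_j|\langle W,v_j\rangle|/(1+j)$ has Gaussian tails. The series (2) defines $\langle W,s\rangle$ simultaneously for all mixtures, with

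$$|\langle W,s\rangle|\le Z|s|_*.\tag{8}$$

Write $D(s)=2\langle W,s\rangle-\|s\|^2$. For a convex set $S$ containing $0$, we call $F=\max_SD$ its *value* and denote the maximizer by $\hat s$. The maximum is attained for all sets used below. For $s\in S$,

$$\langle W-\hat s,s-\hat s\rangle\le0,\qquad \|s-\hat s\|^2\le F-D(s).\tag{9}$$

In particular $\|\hat s\|^2\le F$, with equality for cones. Under shifts of $W$ in $L^2$, the map $\hat s$ is 1-Lipschitz and $\nabla F=2\hat s$. We shall use the Gaussian Poincaré inequality and covariance identity,

$$\operatorname{Var}\Phi\le\mathbf E\|\nabla\Phi\|^2,\qquad \operatorname{Cov}(\Phi,\Phi')=\int_0^1\mathbf E\langle\nabla\Phi(W),\nabla\Phi'(W^t)\rangle\,dt,\tag{10}$$

where $W^t$ is a white noise having correlation $t$ with $W$.

Put $T=L/2-\log L$. Let $\Theta_n=\Theta$ if $\Theta$ is bounded, and $\Theta_n=[-T,T]$ if $\Theta=\mathbb R$. The Gaussian counterpart of $\Lambda_n$ is the value $F_n$ of

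$$S_n=\{s_G:\ G(\Theta_n)=1\},$$

with maximizer $\hat s_n$.

Finally, let $b_\tau(x)=\varphi(x-2\tau)^{1/2}$. The process $\langle W,b_\tau\rangle$ is stationary with covariance $e^{-(\tau-\tau')^2/2}$. For an interval $J$, let $V(J)$ be the value of the cone $\{\int_Jb_\tau\,d\nu:\nu\ge0\}$. Two universal constants are defined by

$$\kappa=\lim_{t\to\infty}\frac{\mathbf EV([0,t])}t,\qquad \sigma^2=\lim_{t\to\infty}\frac{\operatorname{Var}V([0,t])}t.\tag{11}$$

Lemma 5.5 shows that these limits exist, are finite and satisfy $\sigma^2\ge2\kappa>0$.

**4. Asymptotic inference.** We consider two settings.

(A1) $\Theta$ is a compact interval, and the support of $G_0$ is infinite and lies in the interior of $\Theta$. We enlarge $a$ so that $\Theta\subset[-a,a]$.

(A2) $\Theta=\mathbb R$, and $G_0$ is any distribution with compact support.

THEOREM 4.1. *Under* (A1), *as $n\to\infty$,*

$$\frac{\Lambda_n-p_n}{\sqrt{2p_n}}\xrightarrow{d}N(0,1),\qquad \frac{4nH^2(f_{\hat G},f_0)-p_n}{\sqrt{2p_n}}\xrightarrow{d}N(0,1).$$

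The test that rejects above the $(1-\alpha)$ quantile of $\chi^2_{p_n}$ therefore has asymptotic level $\alpha$. Each $\gamma_m$ is a ratio of consecutive Hankel determinants of the moments of $G_0$, so $p_n$ is directly computable. No smoothness of $G_0$ is required.

THEOREM 4.2. *Under* (A2), *with $\mu_n=\mathbf EF_n$,*

$$\frac{\Lambda_n-\mu_n}{\sqrt{2p_n+\sigma^2L}}\xrightarrow{d}N(0,1),\qquad \frac{4nH^2(f_{\hat G},f_0)}{p_n+\kappa L}\xrightarrow{p}1.$$

*The centering satisfies*

$$-o(L)\le\mu_n-p_n-\kappa L\le o(L)+Cp_n^{5/6},\tag{12}$$

*and $\mu_n=\kappa L+O(L^{1/4})$ if $G_0$ has finite support.*

For finite support $p_n$ is bounded, and we obtain the following.

COROLLARY 4.1. *If $\Theta=\mathbb R$ and $G_0$ has finite support, in particular under homogeneity, then*

$$\frac{\Lambda_n-\kappa\sqrt{2\log n}}{\sigma(2\log n)^{1/4}}\xrightarrow{d}N(0,1).$$

The lower bound of Jiang and Zhang (2019) thus has the correct order, and the limit is the same for all finite mixtures.

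If $G_0$ dominates a positive multiple of Lebesgue measure on some interval, comparison with Legendre polynomials gives $\gamma_m\ge c^m$. Stirling's formula then yields $p_n\sim\log n/\log\log n$.

COROLLARY 4.2. *Under* (A1) *or* (A2), *both $\Lambda_n$ and $4nH^2(f_{\hat G},f_0)$ are at most $(1+o_p(1))\log n/\log\log n$. Both are asymptotically equivalent to this bound in probability if $G_0$ dominates a positive multiple of Lebesgue measure on some interval.*

This replaces the bound $O_p((\log n)^2)$ for $nH^2$ quoted in Section 3 by an exact asymptotic. By (12), the $\chi^2_{p_n}$ calibration fails for unrestricted locations, since $L/\sqrt{p_n}\to\infty$.

We note the limits of these results. They hold for each fixed $G_0$, and the slow growth of $p_n$ and $L$ suggests slow convergence. We have no closed form for $\kappa$ or $\sigma^2$. Under (A2) with infinite support, (12) determines $\mu_n$ to first order but not in general to within a standard deviation, so the centering must then be taken from its definition.

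**5. Proof of the theorems and auxiliary results.** The first two lemmas reduce the problem to the Gaussian model.

LEMMA 5.1. *The sample and $W$ can be constructed on one probability space so that, uniformly over $G$ on $\Theta_n$ with $\|s_G\|\le L^2$,*

$$2\ell_n(G)=D(s_G)+o_p(L^{-10}),\qquad 4nH^2(f_G,f_0)=\|s_G\|^2+o(1).$$

LEMMA 5.2. *Under* (A2), *let $\bar G$ be $\hat G$ conditioned on $[-T,T]$. Then $\ell_n(\hat G)-\ell_n(\bar G)$ and $nH^2(f_{\hat G},f_{\bar G})$ are $O_p(\log^4L)$.*

The next two lemmas locate the truncation from above and from below. For a distribution $G$ and $B\ge a$, write

$$s^B=\sqrt n\Big(\int_{|\theta|\le B}\psi_\theta\,dG-\int\psi_\theta\,dG_0\Big).$$

LEMMA 5.3. *Let $k>p_n$ be even and sufficiently large.*

(a) *For $K\ge k$ there is a subspace $E_K$ of dimension at most $K$, not depending on $G$, such that for $a\le B\le\sqrt K$,*

$$\min_{u\in E_K}|s^B-u|_*\le e^{C\sqrt K}B^{K-k}\sqrt{k!/K!}\,(1+\|s_G\|).$$

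(b) *If $|\theta|\ge\sqrt k+k^{1/3}$, then $|\langle s^{\sqrt k},e_\theta\rangle|\le e^{-k^{2/3}/5}(1+\|s_G\|)$.*

LEMMA 5.4. *Let $G_0$ have infinite support. There is a constant $C_0$ such that, if $r$ is even, sufficiently large and $\rho_r\le e^{-C_0\sqrt r}$, then an $r$-dimensional subspace $E$ has the following property. For each $u\in E$ with $\|u\|\le e^{\sqrt r}$ there is a distribution $G_u$, supported within distance $e^{-\sqrt r}$ of the support of $G_0$, with $|s_{G_u}-u|_*\le e^{-\sqrt r}$.*

The last two lemmas deal with distant masses and with asymptotic normality.

LEMMA 5.5. (a) *The limits* (11) *exist and are finite, $\sigma^2\ge2\kappa>0$, and $\mathbf EV([0,t])=\kappa t+O(1)$.*

(b) *Let $L^{1/8}\le B=o(L)$. Let $V_\pm$ be the values of the cones of functions $s=\int e_\theta\,d\nu$, with $\nu\ge0$ supported in $B\le\pm\theta\le T$. For such functions $\nu(\mathbb R)\le C\sqrt L\|s\|$. Moreover,*

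$$\mathbf EV_\pm=\kappa L/2+o(L),\qquad \operatorname{Var}V_\pm=\sigma^2L/2+o(L).$$

*If $G_0$ has finite support, then $\mathbf EV_\pm=\kappa L/2+O(B)$.*

LEMMA 5.6. *If $\mathbf EF_n=o((\operatorname{Var}F_n)^2)$, then $(F_n-\mathbf EF_n)/\sqrt{\operatorname{Var}F_n}\xrightarrow{d}N(0,1)$.*

We now fix the orders. The symbol $\varepsilon$ denotes deterministic bounds that are smaller than every negative power of $p_n$ under (A1), and of $L$ under (A2).

Under (A1), take $k=p_n+2$, $B=a$ and $K=k+\lceil C_1\sqrt k/\log k\rceil$ with $C_1$ large, and set $V_\pm=0$. Under (A2), let $k$ be the smallest even integer exceeding $\max(p_n,L^{1/4})$, and take

$$B=\sqrt k+k^{1/3},\qquad K=\lceil(\sqrt k+3k^{1/3})^2\rceil.$$

The logarithm of $B^{K-k}\sqrt{k!/K!}$ is at most $-(K-k)\log(\sqrt k/a)$ in the first case, and equals $-(3+o(1))k^{2/3}$ in the second. In both cases the bound of Lemma 5.3(a) is $\varepsilon(1+\|s_G\|)$.

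By (7), the hypothesis of Lemma 5.4 holds for an even $r=p_n-O(\sqrt{p_n}/\log p_n)$ when $p_n$ is large. We use this $r$, except under (A2) with $p_n<L^{1/4}$, where we take $r=0$, $E=\{0\}$ and $G_u=G_0$. Orthogonal projections are denoted by $\Pi$.

PROPOSITION 5.1. *With $U=\|\Pi_{E_K}W\|^2+V_++V_-$,*

$$F_n\le U+\varepsilon(1+Z^2+U).\tag{13}$$

*Furthermore, $2\sup_{G(\Theta_n)=1}\ell_n(G)=F_n+o_p(L^{-10})$. With probability tending to one, $2\ell_n(G)\le-L^4/4$ for all $G$ on $\Theta_n$ with $\|s_G\|\ge L^2$.*

PROOF. Write $s=s_G=s^B+s_++s_-$, with $s_\pm$ in the cones of Lemma 5.5(b); these two terms vanish under (A1). Under (A2), the functions $s_+$, $s_-$ and $s^B-s^{\sqrt k}$ are nonnegative. Put $\Sigma^2=\|s^B\|^2+\|s_+\|^2+\|s_-\|^2$. Lemma 5.3(b) and the bound on $\nu(\mathbb R)$ give

$$\Sigma^2\le\|s\|^2+2|\langle s^{\sqrt k},s_++s_-\rangle|\le\|s\|^2+\varepsilon(1+\|s\|)\Sigma.$$

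Hence $\Sigma\le\|s\|+\varepsilon(1+\|s\|)$ in both settings. Now use $\langle W,s_\pm\rangle\le\sqrt{V_\pm}\|s_\pm\|$, Lemma 5.3(a), (8) and the Cauchy–Schwarz inequality to obtain

$$\langle W,s\rangle\le\sqrt U\|s\|+\varepsilon(Z+\sqrt U)(1+\|s\|).$$

This implies (13).

As $U=O_p(L^2)$, with probability tending to one $\|\hat s_n\|<L^2$, and $D(s)\le-L^4/2$ for all $s\in S_n$ with $\|s\|=L^2$. The remaining claims follow from Lemma 5.1, since $\ell_n$ is concave on segments starting at $G_0$ and $\ell_n(G_0)=0$. □

PROOF OF THEOREM 4.1. By Proposition 5.1, Lemma 5.1 and (9),

$$\Lambda_n=F_n+o_p(1),\qquad 4nH^2(f_{\hat G},f_0)=\|\hat s_n\|^2+o_p(1).$$

Choose $u\in E$ of norm $e^{\sqrt r}$ in the direction of $\Pi_E(W-\hat s_n)$. For large $n$, $G_u$ is supported in $\Theta$. Apply (9) with $s=s_{G_u}$, and note that $\langle W-\hat s_n,\hat s_n\rangle\le F_n$. This gives

$$e^{\sqrt r}\|\Pi_E(W-\hat s_n)\|\le F_n+(Z+C\sqrt{F_n})e^{-\sqrt r}=O_p(p_n).$$

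Together with (13), we obtain

$$\|\Pi_EW\|^2-o_p(1)\le\|\hat s_n\|^2\le F_n\le\|\Pi_{E_K}W\|^2+o_p(1).$$

The outer norms are chi-square variables with $r$ and at most $K$ degrees of freedom. Both $r$ and $K$ equal $p_n+o(\sqrt{p_n})$, which proves the theorem. □

PROOF OF THEOREM 4.2. By Lemma 5.2 and Proposition 5.1,

$$\Lambda_n=F_n+O_p(\log^4L).\tag{14}$$

They also show that $\|s_{\bar G}\|\le L^2$ with probability tending to one. Lemma 5.1 and (9) then give $\|s_{\bar G}-\hat s_n\|^2=O_p(\log^4L)$, so that

$$2\sqrt n\,H(f_{\hat G},f_0)=\|\hat s_n\|+O_p(\log^2L).\tag{15}$$

We compare $F_n$ with

$$F^0=\|\Pi_EW\|^2+V_++V_-,\qquad \tfrac12\nabla F^0=s^0=\Pi_EW+\hat s_++\hat s_-,$$

where $\hat s_\pm$ are the maximizers for the two cones.

The space $E$ and the two cones are nearly orthogonal. For a unit vector $u\in E$ and $|\theta|\ge B$, Lemma 5.3(b) applied to $G_u$ gives $|\langle u,e_\theta\rangle|\le\varepsilon$. For $\theta\ge B$ and $\theta'\le-B$, (1) gives $\langle\psi_\theta,\psi_{\theta'}\rangle\le Ce^{\theta\theta'}\le C$, so $\langle e_\theta,e_{\theta'}\rangle\le\varepsilon$ by (3). With the bound on $\nu(\mathbb R)$, all cross terms are at most $\varepsilon$ times the product of the norms. Hence $\|s^0\|^2$ and $D(s^0)$ both equal $F^0(1+O(\varepsilon))$. By (10) and Lemma 5.5,

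$$\mathbf EF^0=p_n+\kappa L+o(L),\qquad \operatorname{Var}F^0=2p_n+\sigma^2L+o(L).\tag{16}$$

Next we show that $s^0$ is nearly attainable. By Gaussian concentration, the event $\{Z+U+F^0\le L^3\}$ has probability at least $1-\varepsilon$. On this event let $u=\Pi_EW$, and write $\hat s_++\hat s_-=\sqrt n\int\psi_\theta\,dG'$ with $G'\ge0$. By (3), the mass $\pi$ of $G'$ satisfies $\sqrt n\,\pi\le\varepsilon$. The distribution $G=(1-\pi)G_u+G'$ is supported in $\Theta_n$, and

$$s_G=(1-\pi)s_{G_u}+\hat s_++\hat s_--\pi\sqrt{nf_0}.$$

Thus $\|s_G-s^0\|\le\varepsilon$ and $|D(s_G)-F^0|\le\varepsilon$. By (9),

$$\|\hat s_n-s^0\|^2\le2(F_n-F^0)+\varepsilon$$

on this event. The complement contributes at most $\varepsilon$ to the expectations, because $F_n$ and $F^0$ have second moments $O(L^4)$. Using (13), we find

$$\mathbf E\|\hat s_n-s^0\|^2\le2(\mu_n-\mathbf EF^0)+\varepsilon\le2(K-r)+\varepsilon.\tag{17}$$

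Here $K-r=O(p_n^{5/6}+L^{1/4})$. So (16) and (17) imply (12). For finite support we have $r=0$, $K=O(L^{1/4})$ and $B=O(L^{1/8})$, and Lemma 5.5(b) gives $\mu_n=\kappa L+O(L^{1/4})$.

By (10) and (17), $\operatorname{Var}(F_n-F^0)=o(p_n+L)$. Hence $\operatorname{Var}F_n\sim2p_n+\sigma^2L$. Lemma 5.6 applies and, with (14), yields the normal limit. Finally, (16) and (17) show that $\|\hat s_n\|^2/(p_n+\kappa L)\to1$ in probability, and (15) gives the assertion about the loss. □

## APPENDIX

We first record a crude bound. Let $j_n\sim2\log n/\log\log n$ be even.

LEMMA A.1. *Suppose $G$ is supported in $[-L-a,L+a]$ and $\sqrt n\,H(f_G,f_0)\le L^3$. Let $G^\circ$ be its restriction to $|\theta|\le\sqrt{j_n}$, and $h_0=f_{G^\circ}/f_0-1$. Uniformly in $G$ and $x$,*

$$|h_0(x)|+|h_0'(x)|\le n^{-1/2+o(1)}e^{|x|\sqrt{j_n}}.$$

PROOF. Put $t=\sqrt{j_n}$. For $j\le j_n$, (4) and the Cauchy–Schwarz inequality give

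$$\Big|\int\theta^j\,d(G-G_0)\Big|\le2H(f_G,f_0)\sqrt{j!}\,e^{(L+2a)\sqrt j}\le n^{-1/2+o(1)}t^j.$$

Since $a^{j_n}\le n^{-1/2}t^{j_n}$, it follows that $\int\theta^{j_n}d(G+G_0)\le n^{-1/2+o(1)}t^{j_n}$. This controls the lower moments of $G-G^\circ$ and the higher moments of $G^\circ$ and $G_0$. We obtain

$$\Big|\int\theta^jd(G^\circ-G_0)\Big|\le n^{-1/2+o(1)}t^j\qquad\text{for all }j.$$

Insert this in the Hermite expansion of $h_0$, and use (1), $He_j'=jHe_{j-1}$ and $\sum t^j|He_j(x)|/j!\le e^{t|x|+t^2/2}$. □

By (1), for large $n$ the set $I=\{x:nf_0(x)\ge1\}$ is an interval with

$$[-L+a+1,\,L-a-1]\subset I\subset[-L-a,\,L+a].$$

Also $n\mathbf P(X_1\notin I)=O(1/L)$. In the next two proofs we may therefore assume that all observations lie in $I$.

PROOF OF LEMMA 5.1. Let $s=s_G$, $h=f_G/f_0-1$ and $w=\min(1,\sqrt{nf_0})$. We claim that, for large $n$,

$$(|h|+|h'|)\,w\le L^{-30}(1+|x|)^{-3}.\tag{18}$$

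Write $h=h_0+h_++h_-$, where $h_\pm\ge0$ comes from the part of $G$ on $\pm\theta>\sqrt{j_n}$. Lemma A.1 handles $h_0$. By symmetry it remains to treat $h_+$, which is increasing and satisfies $h_+'\le2Lh_+$.

Put $g_+=\sqrt{nf_0}\,h_+$. On $[2T,2T+1]$ we have $nf_0=n^{o(1)}$, so $g_+\le s+1$ there. Hence $g_+\le2L^2$ at some point of this interval. Since $G$ is supported in $[-T,T]$, we have $(\log g_+)'\le T-x/2+a/2$. Therefore

$$g_+(x)\le CL^2e^{-(x-2T)^2/5},\qquad x\ge2T+1.$$

For $x\ge x_1=L-a-1$ we have $x-2T\ge\log L$, and $h_+w\le g_+$ gives the required bound. For $x\le x_1$ use $h_+(x)\le h_+(x_1)\le g_+(x_1)$ and $w(1+|x|)^3\le CL^3$. This proves (18).

Let $\Phi_0$ be the distribution function of $f_0$, and $\xi(x)=\#\{i:X_i\le x\}-n\Phi_0(x)$. By Komlós, Major and Tusnády (1975), there is a Brownian bridge $\mathbb B$ with

$$\sup_x|\xi(x)-\sqrt n\,\mathbb B(\Phi_0(x))|=O_p(\log n).$$

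Represent $\mathbb B(\Phi_0(x))$ as $\langle W,\sqrt{f_0}(1_{(-\infty,x]}-\Phi_0(x))\rangle$. Since $\min(\Phi_0,1-\Phi_0)\le Cf_0$, the law of the iterated logarithm gives $|\mathbb B(\Phi_0(x))|\le O_p(1)(1+|x|)\sqrt{f_0(x)}$. Outside $I$ we also have $|\xi|\le Cnf_0\le Cw$. Thus

$$|\xi-\sqrt n\,\mathbb B(\Phi_0)|\le O_p(L^2)(1+|x|)w\ \text{ on }\mathbb R,\qquad |\xi|\le O_p(L^2)\sqrt{nf_0}\ \text{ on }I.$$

Integration by parts and (18) yield

$$\sum_ih(X_i)-\langle W,s\rangle=-\int h'\,\{\xi-\sqrt n\,\mathbb B(\Phi_0)\}\,dx=o_p(L^{-10}).$$

On $I$ put $q=h-\log(1+h)$, so that $|q'|\le2|hh'|$. Another integration by parts gives

$$\sum_iq(X_i)=n\int_Iqf_0+O_p(L^{-28})\Big(1+\int_I|s|\Big)=\tfrac12\|s\|^2+o_p(L^{-10}).$$

The last step uses $|h|\le L^{-30}$ on $I$ and $\int_{I^c}s^2\le CL^{-60}$, both from (18). Subtracting the two displays proves the first assertion. The same two bounds prove the second. □

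PROOF OF LEMMA 5.2. By the facts quoted in Section 3, we may assume that Lemma A.1 applies to $\hat G$. Let $G_1,G_+,G_-$ be its restrictions to $[-T,T]$, $(T,\infty)$ and $(-\infty,-T)$. Put $\pi=1-G_1(\mathbb R)$ and $\delta=n^{-1/3}$. Then $f_{G_1}\ge(1-\delta)f_0$ on $|x|\le2L$.

Set $h_\pm=f_{G_\pm}/((1-\delta)f_0)$ and

$$\Gamma_\pm=\sum_i\log(1+h_\pm(X_i))-n\int h_\pm f_0.$$

The inequalities $\log(1+u+v)\le\log(1+u)+\log(1+v)$ for $u,v\ge0$, and $\log(1-\pi)\le-\pi$, give

$$0\le\ell_n(\hat G)-\ell_n(\bar G)\le\Gamma_++\Gamma_-+2\delta n\pi.\tag{19}$$

We treat the plus sign, assuming $G_+\ne0$; the minus sign is symmetric. Choose $x_0=L+O(1)$ with $nf_0(x_0)=L^{12}$. If $h_+(x_0)>1/L$, the interval $[x_0,x_0+1/L]$ would contribute at least $cL^9$ to $nH^2(f_{\hat G},f_0)\le L^6$. Hence $h_+(x_0)\le1/L$. For $T\le\theta\le L+a$ we have $\varphi(x_0-\theta)/f_0(x_0)\ge n^{3/4-o(1)}$. Applying this on both sides gives $\pi\le n^{-3/4+o(1)}$, so $\delta n\pi\to0$.

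Let $g=\log(1+h_+)$ and $\omega(x)=\exp\{(T-a-1)\min(x-x_0,0)\}$. For $x\le x_0$,

$$(\log g)'\ge\frac{(\log h_+)'}{1+h_+}\ge T-a-\tfrac12.$$

So $u=g/\omega$ is nondecreasing on $\mathbb R$ and vanishes at $-\infty$. Define

$$\xi_\omega(x)=\sum_i\omega(X_i)1_{\{X_i>x\}}-n\int_x^\infty\omega f_0,\qquad \Omega(x)=n\int_x^\infty\omega^2f_0.$$

Let $x_*$ be the right endpoint of $I$. By (1), $\Omega(x_*)\ge c/L$ and $\Omega(-\infty)\le CL^{12}\exp\{(x_0-2T+3a+2)^2/2\}$. Hence

$$R=1+\log\{\Omega(-\infty)/\Omega(x_*)\}=O(\log^2L).$$

Symmetrization and Doob's inequality give $\mathbf E\sup_{y\ge x}\xi_\omega(y)^2\le C\Omega(x)$. Splitting the line where $\Omega$ halves, we find that $Y=\sup_{x\le x_*}\xi_\omega^2/\Omega$ has $\mathbf EY\le CR$. Beyond $x_*$ we have $\xi_\omega\le0$. Integration by parts and the Cauchy–Schwarz inequality now give

$$\begin{aligned}\sum_ig(X_i)-n\int gf_0&=\int\xi_\omega\,du\le\sqrt Y\Big\{u(x_*)\sqrt{\Omega(x_*)}+\int_{-\infty}^{x_*}\frac{u\,|d\Omega|}{2\sqrt\Omega}\Big\}\\&\le2\sqrt{YR}\,\Big(n\int g^2f_0\Big)^{1/2}.\end{aligned}$$

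Put $\Psi_\pm=n\int\{h_\pm-\log(1+h_\pm)\}f_0$. Since $h_+-g\ge g^2/2$, we have shown that

$$\Gamma_\pm\le O_p(\log^2L)\sqrt{\Psi_\pm}-\Psi_\pm.$$

With (19), this proves the first assertion and shows that $\Psi_\pm=O_p(\log^4L)$.

On $|x|\le2L$,

$$0\le\sqrt{f_{\hat G}}-\sqrt{f_{G_1}}\le\sqrt{f_0}\sum_\pm(\sqrt{1+h_\pm}-1),$$

and $(\sqrt{1+h}-1)^2\le h-\log(1+h)$. The region $|x|>2L$ contributes at most $n\pi\,\mathbf P(|N(0,1)|>L-a)=o(1)$ to $nH^2(f_{\hat G},f_{G_1})$. Finally, $nH^2(f_{G_1},f_{\bar G})\le n\pi^2\to0$. The second assertion follows. □

PROOF OF LEMMA 5.3. Let $t_1,\dots,t_k$ be the zeros of $P_{k/2}^2$, let $t_j=0$ for $j>k$, and put $N_j(\theta)=\prod_{i\le j}(\theta-t_i)$. Then $N_k\ge0$. Since $k>p_n$, we have $\int N_k\,dG_0\le\sqrt{k!/n}$. By (5),

$$\int N_k\,d(G+G_0)\le e^{C\sqrt k}\sqrt{k!/n}\,(1+\|s_G\|).\tag{20}$$

For $|\theta|\le\sqrt K$, Newton's interpolation formula reads

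$$\psi_\theta=\sum_{j<K}N_j(\theta)d_j+N_K(\theta)r_\theta,\tag{21}$$

where

$$d_j=\frac1{2\pi i}\oint_{|z|=\sqrt{j+1}+a}\frac{\psi_z\,dz}{N_{j+1}(z)},\qquad r_\theta=\frac1{2\pi i}\oint_{|z|=\sqrt K+a}\frac{\psi_z\,dz}{N_K(z)(z-\theta)}.$$

On $|z|=\sqrt j+a$ we have $|N_j(z)|\ge j^{j/2}$. Suppose a seminorm $q$ satisfies $q(\psi_z)\le C(1+|z|)^4e^{|z|^2/2}$ for $|z|\le\sqrt K+a$. Stirling's formula then gives

$$q(d_j)\le e^{C\sqrt K}/\sqrt{j!},\qquad q(r_\theta)\le e^{C\sqrt K}/\sqrt{K!}.\tag{22}$$

For (a), take $q=|\cdot|_*$ and $E_K=\operatorname{span}(d_0,\dots,d_{K-1})$. Integrate (21), and use $|N_K(\theta)|\le B^{K-k}N_k(\theta)$ on $|\theta|\le B$, together with (20).

For (b), take $K=k$ and fix $\theta$ as in the statement. If $z=u+iy$ and $|z|\le|\theta|$, then (1) gives

$$|\langle\psi_z,\psi_\theta\rangle|\le Ce^{u\theta+y^2/2}\le Ce^{|z||\theta|}.$$

By (3),

$$|\langle\psi_z,e_\theta\rangle|\le C\exp\{|z|^2/2-(|\theta|-|z|)^2/2+a|\theta|\}.$$

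So (22) holds for $q(s)=e^{k^{2/3}/4}|\langle s,e_\theta\rangle|$.

For $j<k$ and $|t|>\sqrt k$,

$$|N_j(t)|\le(\sqrt k-a)^{j-k}N_k(t)\le e^{C\sqrt k}\sqrt{j!/k!}\,N_k(t).$$

With (5) and (20), the coefficient of $d_j$ in $s^{\sqrt k}$ is therefore at most $e^{C\sqrt k}\sqrt{j!}\,(1+\|s_G\|)$ in absolute value. Bounding the remainder by (20), we obtain $q(s^{\sqrt k})\le e^{C\sqrt k}(1+\|s_G\|)$. This implies (b). □

PROOF OF LEMMA 5.4. Let $m=r/2$, and let $\mathcal J$ be multiplication by $\theta$ on $L^2(G_0)$. In the orthonormal basis $q_i=P_i/\sqrt{\gamma_i}$ it is a Jacobi matrix, with off-diagonal entries $\lambda_i=\sqrt{\gamma_i/\gamma_{i-1}}\le a$. Consider the $r$-parameter family

$$A=\sum_{i=0}^{m-1}\beta_i\,q_i\otimes q_i+\sum_{i=1}^m\alpha_i(q_{i-1}\otimes q_i+q_i\otimes q_{i-1}).$$

Let $G_A$ be the spectral measure of $\mathcal J+A$ at the constant function $1$. Its support is within $\|A\|$ of that of $G_0$. Define

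$$\delta_A(Q)=\frac d{dt}\Big|_{t=0}\int Q\,dG_{tA},\qquad u_A=\frac d{dt}\Big|_{t=0}s_{G_{tA}}.$$

Both are linear in $A$. Let $E$ be the set of all $u_A$.

For small $t$, the recurrence coefficients of the orthogonal polynomials of $G_{tA}$ are the entries of $\mathcal J+tA$. The monic polynomial of degree $i$ has squared norm $\prod_{l\le i}(\lambda_l+t\alpha_l)^2$. The second coefficient of the one of degree $i+1$ is minus the sum of the first $i+1$ diagonal entries. Differentiating the norm, and the orthogonality of the latter polynomial to $P_i$, gives

$$\delta_A(P_i^2)=2\gamma_i\sum_{l\le i}\alpha_l/\lambda_l,\qquad \delta_A(P_iP_{i+1})=\gamma_i\sum_{l\le i}\beta_l.$$

Apply (5) to $G_{tA}$ and let $t\to0$. Taking differences in $i$ and using (7), we find

$$|\alpha_i|/\lambda_i,\ |\beta_i|\le e^{C\sqrt r}\|u_A\|\rho_{2i}.\tag{23}$$

Hence $\dim E=r$. Since $\rho_{2i}\le C\rho_r$ by (7), also $\|A\|\le e^{C\sqrt r}\|u_A\|\rho_r$. This is at most $e^{-\sqrt r}$ if $\|u_A\|\le e^{\sqrt r}$ and $C_0$ is large.

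Let $\mathcal R=(z-\mathcal J)^{-1}$ and $\mathcal R_A=(z-\mathcal J-A)^{-1}$ on the circle $|z|=\sqrt r+a+1$, where $\|\mathcal R_A\|\le1$. The resolvent identity yields

$$s_{G_A}-u_A=\frac{\sqrt n}{2\pi i}\oint\psi_z\,\langle1,\mathcal RA\mathcal R_AA\mathcal R1\rangle\,dz.\tag{24}$$

By orthogonality,

$$\Big|\int\frac{q_i(\theta)}{z-\theta}\,dG_0\Big|=\frac1{|q_i(z)|}\Big|\int\frac{q_i(\theta)^2}{z-\theta}\,dG_0\Big|\le\sqrt{\gamma_i}\,r^{-(i+1)/2}.$$

With (23), this gives

$$\|A\mathcal R1\|\le e^{C\sqrt r}\|u_A\|\sum_{i\le m}\tau_i,\qquad \tau_i=\Big(\frac{(2i)!}{n\gamma_ir^i}\Big)^{1/2}.$$

Since $r!/(2i)!\ge(r/e)^{r-2i}$, we have $\tau_i/\tau_m\le(ae/\sqrt r)^{m-i}\le1$. Now (3), (24) and Stirling's formula give

$$|s_{G_A}-u_A|_*\le e^{C\sqrt r}\sqrt n\,e^{r/2}\tau_m^2\|u_A\|^2\le e^{C\sqrt r}\rho_r\|u_A\|^2.$$

The constants $C$ do not depend on $C_0$. The lemma follows with $G_u=G_A$ when $C_0$ is large. □

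PROOF OF LEMMA 5.5. Consider any family of nonnegative functions $b_\tau$ with

$$c\,1_{\{|\tau-\tau'|\le1\}}\le\langle b_\tau,b_{\tau'}\rangle\le Ce^{-c(\tau-\tau')^2},\qquad\|\partial_\tau b_\tau\|\le C.\tag{25}$$

The variables $\zeta_i=\sup_{i\le\tau\le i+1}|\langle W,b_\tau\rangle|$ have bounded moments of all orders. For $\nu\ge0$,

$$\Big\|\int b_\tau\,d\nu\Big\|^2\ge c\sum_i\nu([i,i+1))^2.$$

This ensures that a maximizing measure exists on a compact interval, and gives $\nu(\mathbb R)\le C\sqrt L\|\int b_\tau d\nu\|$ on an interval of length $O(L)$. A maximizing $\nu$ satisfies $\int\langle b_\tau,b_{\tau'}\rangle\,d\nu(\tau')=\langle W,b_\tau\rangle$ on its support. Hence

$$\nu([i,i+1])\le C\zeta_i.\tag{26}$$

(a) For adjacent intervals $J,J'$, nonnegativity of the inner products gives

$$0\le V(J)+V(J')-V(J\cup J')\le2\langle\hat s_J,\hat s_{J'}\rangle.$$

By (25) and (26), the right side has second moment bounded uniformly in $J,J'$. The mean of $V$ is thus additive up to $O(1)$, and $\mathbf EV([0,t])=\kappa t+O(1)$. To see that $\kappa>0$, place mass $\langle W,b_\tau\rangle_+$ at each point $\tau$ of a grid of large fixed spacing. Each point contributes $1/2$ in expectation, and the cross terms are arbitrarily small.

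Similarly, (10), (25) and (26) give $\operatorname{Cov}(V(J),V(J'))=O(1)$, and $v(t)=\operatorname{Var}V([0,t])\le C(1+t)$. Therefore

$$v(t+t')=v(t)+v(t')+O(\sqrt{1+t+t'}).$$

A sequence with $v_{i+j}\le v_i+v_j+C\sqrt{i+j}$ has a limit of $v_i/i$ [de Bruijn and Erdős (1952)], so $\sigma^2$ exists.

The value of a finitely generated cone is distributed as a mixture of chi-square laws [Shapiro (1988)]. Its variance is therefore at least twice its mean. Restricting $\tau$ to increasingly fine grids and passing to the limit gives $\sigma^2\ge2\kappa$.

(b) We treat the plus sign. Let $a_+$ be the largest support point of $G_0$, and $\chi(x)=\{e^{a_+x}\varphi(x)/f_0(x)\}^{1/2}$. With $\tau=\theta-a_+/2$, the function $\psi_\theta$ is a positive multiple of

$$\tilde b_\tau=b_\tau\,\chi/\chi(2\tau).$$

The derivative $(\log\chi)'=(a_+-M)/2$ lies in $[0,a]$ and tends to zero as $x\to\infty$. So $\tilde b_\tau$ satisfies (25), which proves the bound on $\nu(\mathbb R)$. By dominated convergence,

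$$\eta=\sup_{\tau\ge B-a}\{\|\tilde b_\tau-b_\tau\|+\|\partial_\tau(\tilde b_\tau-b_\tau)\|\}\to0.$$

For finite support, $a_+-M(x)\le Ce^{-cx}$ for $x>0$, and then $\eta\le Ce^{-cB}$.

Let $\nu$ be a maximizing measure for either family on $J=[B-a_+/2,\,T-a_+/2]$. Put $s=\int b_\tau\,d\nu$ and $\tilde s=\int\tilde b_\tau\,d\nu$. The inner products among the $b_\tau$ and $\tilde b_{\tau'}$ differ from $\langle b_\tau,b_{\tau'}\rangle$ by at most $C\min(\eta,e^{-c(\tau-\tau')^2})$. The supremum of $|\langle W,\tilde b_\tau-b_\tau\rangle|$ over a unit interval is $O(\eta)$ in $L^2$. Hence (26) gives

$$\mathbf E|D(s)-D(\tilde s)|+\mathbf E\|s-\tilde s\|^2=O(L\sqrt\eta).$$

It follows that $\mathbf E|V_+-V(J)|=O(L\sqrt\eta)$. By (9), the same bound holds for the mean squared distance between the two maximizers. By (10), it also holds for $\operatorname{Var}(V_+-V(J))$. As $J$ has length $L/2-O(B)$, part (a) gives the remaining assertions. □

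PROOF OF LEMMA 5.6. Let $(W_t)_{0\le t\le1}$ be a cylindrical Brownian motion with $W_1=W$, and put $Y_t=\mathbf E(\hat s_n\mid W_t)$. The Clark–Ocone formula gives

$$F_n-\mathbf EF_n=2\int_0^1\langle Y_t,dW_t\rangle.$$

The quadratic variation $4\int_0^1\|Y_t\|^2dt$ of this continuous martingale has mean $\operatorname{Var}F_n$. Since $Y_t$ is a 1-Lipschitz function of $W_t$, the Poincaré inequality yields

$$\operatorname{Var}\|Y_t\|^2\le4\mathbf E\|Y_t\|^2\le4\mathbf EF_n.$$

The quadratic variation therefore has standard deviation at most $8\sqrt{\mathbf EF_n}=o(\operatorname{Var}F_n)$. Divided by $\operatorname{Var}F_n$, it tends to one in probability. The central limit theorem for continuous martingales completes the proof. □
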